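\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\im}{im}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Aa}{\mathbb A}
\newcommand{\Dd}{\mathbb D}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Ff}{\mathbb F}
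\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sub}{\subseteq}

\title[Anabelian Geometry of Affine Varieties]{Anabelian Geometry of Higher Dimensional Affine Varieties over Algebraically Closed Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a normal affine variety of dimension at least two over an algebraically closed field of positive characteristic is determined, up to perfection, by its \'etale fundamental group, and even by the maximal three-step solvable quotient of that group. This settles the higher dimensional form of a question raised for curves by Harbater and Tamagawa. More generally, we show that every open homomorphism from the fundamental group of a normal variety to that of a normal affine variety either factors through a curve or is induced by a morphism of perfections. The proof first recovers regular functions up to finite correspondences of the additive group. It then removes the finite ambiguity by means of a family of plane curves that is very ample in the sense of Castle and Hasson.
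\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Grothendieck's anabelian conjectures predict that certain varieties, and the dominant morphisms between them, can be read off from their fundamental groups. The list of such varieties was expected to include hyperbolic curves and a basis of open subsets of every smooth variety. Over finitely generated fields of characteristic zero, the statement on morphisms of curves is a theorem of Mochizuki \cite{Moc}, and bases of anabelian open subsets were found by Schmidt and Stix \cite{SS} (see also \cite{Car}). These results depend on the Galois group of the ground field.

In characteristic $p>0$ the fundamental group of an affine variety is large even when the ground field is algebraically closed. Harbater and Tamagawa asked whether, for curves, it already determines the underlying scheme (see \cite{Har}, \cite{Tam99}, and the survey \cite{HOPS}). Over $\overline{\Ff}_p$, Tamagawa proved this in genus zero \cite{Tam99}, and Sarashina for once-punctured elliptic curves with $p$ odd \cite{Sar}. Extending work of Raynaud and of Pop and Sa\"idi, Tamagawa also showed that only finitely many hyperbolic curves over $\overline{\Ff}_p$ share a given fundamental group \cite{Tam04}.

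The same question makes sense in every dimension. The main evidence for a positive answer is Achinger's theorem that connected affine $\Ff_p$-schemes are $K(\pi,1)$ spaces, from which he deduced that the groups $\pi_1(\Aa^n)$ are pairwise non-isomorphic \cite{Ach}. There are also birational results in dimension at least two (\cite{BT}, \cite{Pop}, and the recent preprint \cite{OAI}). Those start from Galois groups of the function field, so they use the covers of all open subsets at once, and they recover only the function field. As far as we know, no affine variety of dimension at least two has been shown to be determined by its own geometric fundamental group.

We answer the question for all normal affine varieties of dimension at least two. A variety $X$ and its perfection $X^{\pf}$ have the same fundamental group, and the absolute Frobenius $\Fr$ acts trivially on it. These turn out to be the only ambiguities (Theorem \ref{T: isom}). In the following statements $k$ and $K$ are arbitrary algebraically closed fields of characteristic $p$.

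\begin{introtheorem}\label{T: intro isom}
Let $X$ and $Y$ be normal affine varieties over $k$ and $K$, with $\dim Y\geq 2$. Every isomorphism $\pi_1(Y)\to\pi_1(X)$ is induced by an isomorphism of schemes $Y^{\pf}\to X^{\pf}$, unique up to a power of Frobenius. In particular,
\[
\Out(\pi_1(Y))\cong\Aut(Y^{\pf})/\Fr^{\Zz}.
\]
\end{introtheorem}

We deduce this from a result on homomorphisms (Theorem \ref{T: hom}). Say that a homomorphism out of $\pi_1(Y)$ \emph{factors through a curve} if all the covers it defines are pulled back along one rational map from $Y$ to a curve (Definition \ref{D: pencil}).

\begin{introtheorem}\label{T: intro hom}
Let $X$ be a normal affine variety over $k$, let $Y$ be a normal variety over $K$, and let $\rho:\pi_1(Y)\to\pi_1(X)$ be an open homomorphism that does not factor through a curve. Then $\rho$ is induced by a dominant morphism of schemes $Y^{\pf}\to X^{\pf}$, unique up to a power of Frobenius.
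\end{introtheorem}

To recover the variety, a small quotient of the group suffices (Theorem \ref{T: solvable}). Write $G^{[3]}$ for the quotient of a profinite group $G$ by its third closed derived subgroup.

\begin{introtheorem}\label{T: intro solvable}
Let $X$ and $Y$ be as in Theorem \ref{T: intro isom}. If $\pi_1(X)^{[3]}\cong\pi_1(Y)^{[3]}$, then $X^{\pf}\cong Y^{\pf}$.
\end{introtheorem}

One step of the proof parallels the work of Castle and Hasson on very ampleness \cite{CH}. A fragment of algebraic geometry often determines a field only up to finite correspondences. Castle and Hasson show that such a correspondence can be replaced by a function once the fragment contains a \emph{very ample} family of plane curves: one in which the curves through two distinct points form a subfamily of codimension at least two. On a one-dimensional group, the translates of a plane curve are very ample exactly when the curve has trivial stabilizer (\cite[\S4.1 and \S7.2]{CH}). For other reconstruction theorems in this circle of ideas, see \cite{CDH} and \cite{CO}.

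Our fragment is the group $\Hom(\pi_1(X),\Ff_p)$ of Artin--Schreier classes, with the subgroups pulled back from curves. Its linear structure attaches to each regular function on $X$ an algebraic function on $Y$, known only up to translation and finite correspondences of $\Ga$. Comparing $f$ with $f^{p+1}$ brings in the curve $y=x^{p+1}$. Its translates are very ample, and they single out a rational function on $Y$. Since a homomorphism of fundamental groups gives only an embedding of one fragment into another, we do not quote the definability theorems of \cite{CH}. We argue directly with Taylor expansions, and no model theory is assumed.

The step that makes this possible is that classes pulled back from curves are visible in the fundamental group (Theorem \ref{T: pencil}). It is an analogue in characteristic $p$ of theorems of Green and Lazarsfeld, Beauville and Arapura (\cite{GL}, \cite{Bea}, \cite{Ara}), and rests on Weissauer's generic vanishing theorem \cite{Wei}. Two other ideas are borrowed. Recovering one-dimensional subfields first, and a linear structure second, is the pattern of Bogomolov's program (\cite{BT}, \cite{Pop}). The use of quasi-endomorphisms of $\Ga$ as scalars goes back to Evans and Hrushovski \cite{EH}.

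The method needs two independent functions. It says nothing about curves, or about homomorphisms that factor through a curve (see Question \ref{Q: curves}).

\section{Notation and preliminaries}

We fix a prime $\ell\neq p$. Varieties are integral, separated and of positive dimension. Homomorphisms of profinite groups are continuous, and are called \emph{open} if their image is open. For a domain $S$ of characteristic $p$ we put $S^{\pf}=\bigcup_nS^{1/p^n}$.

Throughout, $X=\Spec R$ is a normal affine variety over $k$, and $Y$ is a normal variety over $K$ with function field $L$. We write $\CR=R^{\pf}$ and $\Lambda=L^{\pf}$. We fix an algebraic closure $\bar L$, and denote by $\bar N$ the algebraic closure in $\bar L$ of a subfield $N$.

Let $\tilde X$ and $\tilde Y$ be the pro-finite \'etale universal covers. The groups $\pi_1(X)$ and $\pi_1(Y)$ act on the left on their function fields. A morphism of schemes $Y^{\pf}\to X^{\pf}$ is the same as a ring homomorphism $\CR\to\CO(Y)^{\pf}$. Any ring homomorphism $\CR\to\Lambda$ maps $k$ into $K$, because a nonzero function with $\ell^n$-th roots for all $n$ has no zeros or poles. The morphism \emph{induces} $\rho:\pi_1(Y)\to\pi_1(X)$ if the ring homomorphism extends to $\Phi:\CO(\tilde X)^{\pf}\to\CO(\tilde Y)^{\pf}$ with
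\begin{equation}\label{E: equivariant}
\gamma\circ\Phi=\Phi\circ\rho(\gamma)\qquad\text{for all }\gamma\in\pi_1(Y).
\end{equation}
The homomorphisms induced by a given morphism form one conjugacy class. Recall that a dominant morphism of normal varieties over the same field induces an open homomorphism, and that an open immersion induces a surjection.

Put $\wp(x)=x^p-x$ and $H(S)=S/\wp(S)$. We write $[x]$ for the class of $x$, and $[W]$ for the image of a subset $W$. As $[x^p]=[x]$, we have $H(S)=H(S^{\pf})$. For a normal domain $S$, Artin--Schreier theory identifies $H(S)$ with $\Hom(\pi_1(\Spec S),\Ff_p)$, and $H(S)$ embeds in $H(\operatorname{Frac}S)$. A class in $H(L)$ is \emph{unramified on $Y$} if it is a character of $\pi_1(Y)$.

Let $N$ be a function field in one variable over $K$, and $c$ a place of $N$. Every class in $H(N)$ has a representative that is regular at $c$ or has a pole of order prime to $p$. We call such a representative \emph{reduced at $c$}. Its pole order is the \emph{conductor} of the class at $c$. The conductor is zero exactly when the class vanishes over the completion $N_c$.

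We use standard properties of $\ell$-adic sheaves, and the middle perverse $t$-structure of \cite{BBD}. For a character $\chi$ of a fundamental group, $\CL_\chi$ is the associated rank one $\Ql$-sheaf. The one deep input is the generic vanishing theorem of Weissauer \cite{Wei}, which extends the theorem of Kr\"amer and Weissauer \cite{KW} to positive characteristic.

\begin{fact}\label{F: vanishing}
Let $A$ be an abelian variety over $K$ and $\CF$ a perverse $\Ql$-sheaf on $A$, both defined over a finitely generated subfield of $K$. Consider the characters $\chi$ of $\pi_1(A)$ of $\ell$-power order such that $H^i(A,\CF\otimes\CL_\chi)\neq0$ for some $i\neq0$. They lie in a finite union of cosets of groups of the form $\{\chi:\chi|_{\pi_1(B)}=1\}$, with $B\sub A$ a nonzero abelian subvariety.
\end{fact}

\section{Pencils: First Properties}

\subsection{Pencils and Their Classes}

\begin{definition}\label{D: pencil}
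A \emph{pencil} of $L$ is a subfield $K\subset N\sub L$ of transcendence degree one over $K$ that is algebraically closed in $L$. A homomorphism $\pi_1(Y)\to G$ \emph{factors through a curve} if, for some pencil $N$, the composite $\Gal(L^{\mathrm{sep}}/L)\to G$ factors through $\Gal(N^{\mathrm{sep}}/N)$.
\end{definition}

Each $x\in\Lambda\setminus K$ lies in $N^{\pf}$ for exactly one pencil $N$, the \emph{pencil of $x$}. Distinct pencils are algebraically independent over $K$. For a pencil $N$ the map $\Gal(L^{\mathrm{sep}}/L)\to\Gal(N^{\mathrm{sep}}/N)$ is onto. Hence $H(N)$ is a subgroup of $H(L)$, namely the kernel of $H(L)\to H(L\bar N)$.

\begin{lemma}\label{L: two pencils}
If $N\neq N'$ are pencils, then $H(N)\cap H(N')$ is finite.
\end{lemma}
\begin{proof}
The field $N$ is algebraically closed in $N\bar N'$, and symmetrically. So $H(N)\oplus H(N')\to H(NN')$ is injective. The kernel of $H(NN')\to H(L)$ is finite, since the algebraic closure of $NN'$ in $L$ is a finite extension.
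\end{proof}

\begin{lemma}\label{L: ramification}
Let $v$ be a discrete valuation of $L$, trivial on $K$.
\begin{enumerate}
\item Let $N\sub L$ be a function field in one variable over $K$, and suppose $v$ lies over a place $c$ of $N$ with ramification index $m$. The classes in $H(N)$ that become unramified at $v$ have at most $m$ images in $H(N_c)$.
\item If $x\in\Lambda$ has a pole at $v$, then $[\lambda x]$ is unramified at $v$ for only finitely many $\lambda\in K$.
\end{enumerate}
In particular, for $x\in\Lambda\setminus K$ the map $K\to H(L)$, $\lambda\mapsto[\lambda x]$, has finite kernel.
\end{lemma}
\begin{proof}
In (1), a group of $n$ such images defines a totally ramified extension of $N_c$ of degree $n$ inside an unramified extension of $L_v$. So $n$ divides $m$. For (2), replace $x$ by a $p$-power lying in $L$ and apply (1) to $K(x)$. The classes $[\lambda x]$ are distinct over $K((1/x))$. Finally, every nonconstant function has a pole at some $v$.
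\end{proof}

\subsection{Relations Among Three Pencils}

The group $H(N)$ is infinite dimensional. We now show that the classes taking part in a relation with two other fixed pencils have bounded complexity.

\begin{proposition}\label{P: bounded}
Let $N_1,N_2,N_3$ be distinct pencils. There is a finite dimensional $K$-subspace $W\subset N_1$ such that every class in $H(N_1)\cap(H(N_2)+H(N_3))$ that is unramified on $Y$ lies in $[W]$.
\end{proposition}
\begin{proof}
Let $C_i$ be the smooth projective curve with function field $N_i$. Choose a separating element $t_i\in N_i$, that is, one outside $N_i^p$.

\begin{claim}
At each place $c$ of $N_1$, the classes in $H(N_1)\cap(H(N_2)+H(N_3))$ have bounded conductor.
\end{claim}
\begin{proof}
Extend $t_1,t_2$ to a transcendence basis of $L/K$, and let $L_0$ be the separable closure in $L$ of the field it generates. Then $L_0$ contains $N_1$ and $N_2$, and $L/L_0$ is purely inseparable. Replacing $L$ by $L_0$ and $N_3$ by $N_3\cap L_0$ changes none of the groups $H$. So we may assume there are $K$-derivations $\partial_1,\partial_2$ of $L$ with $\partial_it_j=\delta_{ij}$ for $i,j\in\{1,2\}$.

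Let $n=\dim Y$. Normalize $C_1\times C_3\times\Aa^{n-2}$ in $L$, using a transcendence basis of $L$ over $N_1N_3$, and take a prime divisor above $\{c\}\times C_3\times\Aa^{n-2}$. This gives a discrete absolute value $|\cdot|$ on $L$ that lies over $c$ and is trivial on $N_3$. Its valuation ring is a localization of a finitely generated $K$-algebra. So there is a constant $M$ with $|\partial_ix|\leq M|x|$ for all $x\in L$.

Suppose $x_1+x_2+x_3=\wp(w)$, with $x_i\in N_i$ and $w\in L$. Without changing the classes, we can take $x_i$ reduced whenever $|\cdot|$ is nontrivial on $N_i$. Put $r=\max(|x_1|,|x_2|)$, and suppose $r=|x_i|>1$ with $i\in\{1,2\}$. Then $|w|\leq r^{1/p}$ and $|x_3|\leq1$. Applying $\partial_i$ to the relation gives
\[
|\partial_ix_i|=|\partial_ix_3+\partial_iw|\leq Mr^{1/p}.
\]
Fix a uniformizer $s_i$ of $N_i$ for $|\cdot|$. The pole order of $x_i$ is prime to $p$, so $|\partial_ix_i|=r\,|\partial_is_i/s_i|$, and $\partial_is_i\neq0$. This bounds $r$, and with it the conductor of $[x_1]$.
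\end{proof}

Since $N_1$ is algebraically closed in $L$, the element $t_1$ is not a $p$-th power in $L$. So the rational map $Y\dashrightarrow C_1$ is smooth on a dense open set. Choose a finite nonempty $\Sigma\subset C_1$ containing the complement of the image of this set. By Lemma \ref{L: ramification}(1) with $m=1$, the classes in the statement are unramified outside $\Sigma$. They are therefore represented by functions $x\in\CO(C_1\setminus\Sigma)$.

Choose $m_0$ larger than the bounds of the claim at all points of $\Sigma$, and larger than $2p$ times the genus of $C_1$. If $x$ has a pole of order greater than $m_0$ at $c\in\Sigma$, that order must be a multiple $pj$ of $p$. By Riemann--Roch there is a function $w$ whose only pole is at $c$, of order exactly $j$. Subtracting $\wp(\lambda w)$ for a suitable $\lambda\in K$ lowers the pole of $x$ at $c$ and leaves the other polar parts alone. So we can take $W=H^0(C_1,\CO(m_0\Sigma))$.
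\end{proof}

\section{Detecting Pencils in the Fundamental Group}

Here we show that open homomorphisms send classes coming from a curve to classes coming from a curve. Wild ramification is used to produce covers of degree $p$ with arbitrarily large first Betti number. On such a cover, part of the cohomology has to come from an abelian variety, where Fact \ref{F: vanishing} applies.

\begin{theorem}\label{T: pencil}
Let $\rho:\pi_1(Y)\to\pi_1(\Aa^1_k)^{[3]}$ be open, and let $\alpha:H(k[t])\to H(L)$ be the induced map on characters. Then $\im\alpha\sub H(N)$ for some pencil $N$.
\end{theorem}
\begin{proof}
The kernel of $\alpha$ is finite because $\rho$ is open. Shrinking $Y$, we may assume it is smooth and affine. Fix a normal projective compactification $\bar Y$, with $b$ boundary divisors.

Call $P\in k[t]$ \emph{large} if its degree $d$ is prime to $p$ and $(p-1)(d-1)>pb$. Fix a large $P$, and let $C\to\Aa^1$ be the cover $z^p-z=P(t)$. The curve $C$ has one puncture and genus $g=(p-1)(d-1)/2\geq1$. Let $\Gamma$ be the image of $\pi_1(C)$ in $\pi_1(\Aa^1_k)^{[3]}$. Let $Y_1\to Y$ be the connected cover, of degree $1$ or $p$, corresponding to $\rho^{-1}(\Gamma)$.

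Every metabelian quotient of $\pi_1(C)$ is a quotient of $\Gamma$. Hence each character $\xi:\pi_1(C)\to\Ql^\times$ of finite order is a character of $\Gamma$, and $H^1(\Gamma,\xi)=H^1(C,\CL_\xi)$. With coefficients of characteristic zero, pullback along an open homomorphism is injective on $H^1$. So we obtain injections
\begin{equation}\label{E: injection}
H^1(C,\CL_\xi)\hookrightarrow H^1(Y_1,\CL_{\xi\circ\rho}).
\end{equation}
By the Grothendieck--Ogg--Shafarevich formula the left side has dimension at least $2g-1$, so it is never zero.

\begin{claim}
There are a nonconstant morphism $\nu:Y_1\to A$ to an abelian variety, and homomorphisms $\eta:\pi_1(A)\to\Zz_\ell$ and $\eta':\Gamma\to\Zz_\ell$ with the same pullback to $\pi_1(Y_1)$, such that $\eta$ is nonzero on every nonzero abelian subvariety of $A$.
\end{claim}
\begin{proof}
The normalization $\bar Y_1$ of $\bar Y$ in $Y_1$ has at most $pb$ boundary divisors. Let $U$ be its smooth locus, and $U\to A_0$ the Albanese morphism. Kummer theory gives $H^1(U,\mu_{\ell^n})=\operatorname{Cl}(\bar Y_1)[\ell^n]$. The group $\operatorname{Cl}(\bar Y_1)$ is an extension of a finitely generated group by $\operatorname{Pic}^0(A_0)$, by the N\'eron--Severi theorem and \cite[VI, \S1]{Lang}. Thus $H^1(U,\Qq_\ell)=H^1(A_0,\Qq_\ell)$. By purity, this subspace has codimension at most $pb$ in $H^1(Y_1,\Qq_\ell)$.

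The image of $H^1(C,\Qq_\ell)$ in $H^1(Y_1,\Qq_\ell)$ has dimension $2g>pb$. So the two subspaces share a nonzero class, and after scaling it comes from homomorphisms $\eta:\pi_1(A_0)\to\Zz_\ell$ and $\eta':\Gamma\to\Zz_\ell$. Let $A$ be the quotient of $A_0$ by the largest abelian subvariety on which $\eta$ vanishes. Then $\eta$ descends to $A$ and has the required property. The map $\nu$ is nonconstant because $\nu^*\eta\neq0$.
\end{proof}

\begin{claim}
The closure $Z$ of $\nu(Y_1)$ is a curve, and every class in $\im\alpha$ is trivial on a component of the geometric generic fibre of $Y_1\to Z$.
\end{claim}
\begin{proof}
Fix $a\in H(k[t])$, and view it as a $\Ql^\times$-valued character through an embedding of $\Ff_p$. Let $\CL$ be the resulting sheaf on $Y_1$, and put $\CK=R\nu_*\CL$. This complex is defined over a finitely generated field. For each root of unity $\zeta\in\Ql$ of $\ell$-power order, applying \eqref{E: injection} to $\xi=a\cdot\zeta^{\eta'}$ gives
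\[
H^1(A,\CK\otimes\CL_{\zeta^\eta})=H^1(Y_1,\CL\otimes\nu^*\CL_{\zeta^\eta})\neq0.
\]
By the choice of $\eta$, each coset in Fact \ref{F: vanishing} contains $\zeta^\eta$ for only finitely many $\zeta$. So for some $\zeta$, all the sheaves ${}^p\mathcal H^j(\CK)\otimes\CL_{\zeta^\eta}$ have cohomology only in degree zero. It follows that ${}^p\mathcal H^1(\CK)\neq0$, so $\CK\notin{}^pD^{\geq2}$.

A complex $\CK$ lies in ${}^pD^{\geq2}$ if each irreducible closed $Z'\sub A$ has a dense open subset, with inclusion $i$ into $A$, such that $\mathcal H^j(i^!\CK)=0$ for $j<2-\dim Z'$. We check where this can fail. If $Z\not\sub Z'$, then $\nu^{-1}(Z')$ is nowhere dense in the smooth variety $Y_1$. The local cohomology of the lisse sheaf $\CL$ along it therefore vanishes in degrees $0$ and $1$. By base change, $i^!\CK$ lies in degrees at least $2$. If $\dim Z'\geq2$, the condition holds because $\CK$ lies in nonnegative degrees.

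So $Z$ is a curve and the condition fails for $Z'=Z$. This means that $\nu_*\CL$ has a nonzero stalk at the geometric generic point of $Z$, as claimed.
\end{proof}

Let $L_1\subset\bar L$ be the function field of $Y_1$, and $N_1$ the pencil of $L_1$ containing $K(Z)$. By the last claim, $\im\alpha$ vanishes over $L_1\bar N_1$. So its image in $H(L_1)$ lies in $H(N_1)$. This image is infinite and fixed by $\Gal(L_1/L)$. By Lemma \ref{L: two pencils}, $N_1$ is stable under $\Gal(L_1/L)$. Hence $N=N_1\cap L$ is a pencil of $L$ with $\bar N=\bar N_1$. The kernel of $H(L\bar N)\to H(L_1\bar N)$ is generated by $\alpha[P]$, and therefore
\[
\im\alpha\sub H(N)+\Ff_p\cdot\alpha[P].
\]

In particular $\alpha^{-1}(H(N))$ has finite index. By Lemma \ref{L: two pencils}, $N$ does not depend on $P$. The classes with no large representative form a subgroup of infinite index in $H(k[t])$. So some large $P$ has $\alpha[P]\in H(N)$, and using this $P$ we get $\im\alpha\sub H(N)$.
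\end{proof}

We record the outcome in the form used from now on.

\begin{definition}
An additive map $\alpha:H(R)\to H(L)$ \emph{preserves pencils} if its kernel is finite, its image is unramified on $Y$, and for every $f\in\CR\setminus k$ there is a pencil $N_f$ with $\alpha[k[f]]\sub H(N_f)$. It is \emph{non-degenerate} if the $N_f$ are not all equal.
\end{definition}

\begin{corollary}\label{C: preserves}
If $\rho:\pi_1(Y)\to\pi_1(X)^{[3]}$ is open, the induced map $H(R)\to H(L)$ preserves pencils.
\end{corollary}
\begin{proof}
Since $[k[f]]=[k[f^p]]$, we may assume $f\in R$. Then $f:X\to\Aa^1_k$ is dominant, and Theorem \ref{T: pencil} applies to the composite $\pi_1(Y)\to\pi_1(\Aa^1_k)^{[3]}$.
\end{proof}

\begin{remark}\label{R: pencils}
The group $\alpha[kf]$ is infinite by Lemma \ref{L: ramification}, applied to $X$. So by Lemma \ref{L: two pencils}, $N_f$ is the only pencil with $\alpha[kf]\sub H(N_f)$. It follows that $N_h=N_f$ for nonconstant $h\in k[f]$. It also follows that if $N_f\neq N_g$, then $f+g\notin k$ and the three pencils $N_f$, $N_g$, $N_{f+g}$ are distinct.
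\end{remark}

\section{Reconstruction up to Finite Correspondences}

\subsection{Quasi-endomorphisms of the Additive Group}

Let $\Ee=K[F,F^{-1}]$ be the twisted Laurent polynomial ring with $Fc=c^pF$. It is an Ore domain. Its skew field of fractions $\Dd$ is contained in the skew field $K((F))$ of twisted Laurent series. Letting $F$ act as the $p$-th power map makes $\bar L/K$ a left $\Ee$-module. Nonzero elements of $\Ee$ act bijectively, so $\bar L/K$ is a left $\Dd$-vector space. So is $\bar N/K$, for each pencil $N$.

The next lemma is a special case of a standard fact from stable group theory (see \cite{Zie} and \cite{EH}).

\begin{lemma}\label{L: three terms}
For distinct pencils $N_1,N_2,N_3$, the space of triples $(x_1,x_2,x_3)$ with $x_i\in\bar N_i/K$ and $x_1+x_2+x_3=0$ has dimension at most one over $\Dd$.
\end{lemma}
\begin{proof}
Since $\bar N_i\cap\bar N_j=K$ for $i\neq j$, all entries of a nonzero triple are nonzero. Take two nonzero triples, and lift them to $x_i,x_i'\in\bar N_i$ with both sums zero. The locus of $(x_i,x_i')$ over $K$ is an irreducible curve $Z_i\subset\Ga^2$. The first two of these points are independent, so $Z_1+z=-Z_3$ for all $z\in Z_2$. Hence $Z_1$ has infinite stabilizer, and is a coset of a one-dimensional subgroup. Such a subgroup is annihilated by a nonzero additive polynomial in two variables. So $x_1$ and $x_1'$ are $\Dd$-dependent modulo $K$, and therefore so are the two triples.
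\end{proof}

Let $\CM$ be the $\Dd$-span of $\Lambda/K$ in $\bar L/K$, so that $\CM=\Dd\otimes_{\Ee}(\Lambda/K)$. For a pencil $N$, let $\CM_N$ be the $\Dd$-span of $N/K$.

For an $\Ff_p$-vector space $V$, let $\CQ(V)$ be the group of additive maps $k\to V$ modulo those with finite image. Put $\CQ=\CQ(K)$. This is a right $\Ee$-module, by $s\cdot c=cs$ and $s\cdot F=s^{1/p}$. A nonzero element of $\Ee$ acts by composition with an additive surjection $K\to K$ with finite kernel, so it acts bijectively on $\CQ$. Thus $\CQ$ is a right $\Dd$-vector space.

\begin{lemma}\label{L: tensor}
Sending $s\otimes x$ to the map $\mu\mapsto[s(\mu)x]$ defines an injection
\[
\CQ\otimes_{\Dd}\CM=\CQ\otimes_{\Ee}(\Lambda/K)\longrightarrow\CQ(H(L)).
\]
\end{lemma}
\begin{proof}
The map is well defined because $[K]=0$ and $[\lambda x^p]=[\lambda^{1/p}x]$. It suffices to prove injectivity with $\Lambda$ replaced by $S^{\pf}$, where $S$ is the coordinate ring of an affine open subset of $Y$.

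Choose a normal projective compactification of $\Spec S$. Let $S_n\subset S$ be the space of functions with poles of order at most $n$ along each boundary divisor. Then $S_0=K$, and the $p$-th power map $S_n/S_{n-1}\to S_{pn}/S_{pn-1}$ is injective. For $n\geq1$ choose a subspace $B_n\subset S_n$ mapping isomorphically onto a complement of the $p$-th powers in $S_n/S_{n-1}$, and put $B=\bigoplus_nB_n$. Induction on $n$ gives $S=K\oplus\bigoplus_{j\geq0}F^jB$.

So a basis $(b_i)$ of $B$ over $K$ is a basis of $S^{\pf}/K$ over $\Ee$, and $B\to H(S)\sub H(L)$ is injective. Every tensor is a finite sum $\sum s_i\otimes b_i$. If the associated map has finite image, then so does each $s_i$.
\end{proof}

\subsection{The Linear Structure}

We can now attach an algebraic function on $Y$, modulo constants, to each function on $X$.

\begin{proposition}\label{P: linear}
Suppose $\alpha:H(R)\to H(L)$ preserves pencils and is non-degenerate. There are a nonzero $s\in\CQ$, an additive map $\Psi:\CR\to\CM$ with kernel $k$, a ring homomorphism $\theta:k\to\Dd$ and an element $\varphi\in\Dd^\times$ such that for all $f\in\CR\setminus k$ and $c\in k$:
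\begin{enumerate}
\item $\Psi(f)\in\CM_{N_f}$.
\item The map $\mu\mapsto\alpha[\mu f]$ represents $s\otimes\Psi(f)$.
\item $\Psi(cf)=\theta(c)\Psi(f)$ and $\Psi(f^p)=\varphi\Psi(f)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\alpha_f\in\CQ(H(L))$ be the class of $\mu\mapsto\alpha[\mu f]$. It is additive in $f$, and is zero exactly when $f\in k$.

Given $f\notin k$, choose $g$ with $N_g\neq N_f$. By Remark \ref{R: pencils} and Proposition \ref{P: bounded}, $\alpha[kf]\sub[W]$ for a finite dimensional $W\subset N_f$. Lift $\mu\mapsto\alpha[\mu f]$ to an additive map $k\to W$ and expand it in a basis of $W$. This shows that $\alpha_f\in\CQ\otimes\CM_{N_f}$, under the identification of Lemma \ref{L: tensor}.

The triple $(\alpha_f,\alpha_g,-\alpha_{f+g})$ then lies in the tensor product of $\CQ$ with the kernel of
\[
\CM_{N_f}\oplus\CM_{N_g}\oplus\CM_{N_{f+g}}\longrightarrow\CM.
\]
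By Lemma \ref{L: three terms} this kernel has dimension one. So $\alpha_f$ and $\alpha_g$ are pure tensors with the same left factor. The left factor of a nonzero pure tensor is unique up to $\Dd^\times$. Two functions with equal pencils can both be compared with a third whose pencil is different. Hence a single $s$ serves for all $f$. Defining $\Psi$ by $\alpha_f=s\otimes\Psi(f)$ gives (1) and (2).

For $c\in k^\times$, let $s_c\in\CQ$ be the class of $\mu\mapsto s(c\mu)$. Then $s_c\otimes\Psi(f)=\alpha_{cf}=s\otimes\Psi(cf)$. So $s_c=s\cdot\theta(c)$ for a unique $\theta(c)\in\Dd$, and $\Psi(cf)=\theta(c)\Psi(f)$. With $\theta(0)=0$, this identity shows that $\theta$ is a ring homomorphism. The same argument with $\mu\mapsto s(\mu^{1/p})$ gives $\varphi$.
\end{proof}

\begin{remark}
The pair $(s,\Psi)$ may be replaced by $(s\delta,\delta^{-1}\Psi)$ for any $\delta\in\Dd^\times$. For instance, if $X=Y$ and $\alpha$ is the identity, $\Psi(f)$ could be a root of $z^p-z=f$. So the proposition does not by itself give rational functions. This is the gap between non-orthogonality and internality that very ampleness closes in \cite[\S4.1]{CH}.
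\end{remark}

\section{Very Ampleness and the Ring Structure}

The following example explains the argument of this section.

\begin{example}\label{E: curve}
Let $Z\subset\Ga^2$ be the curve $y=x^{p+1}$. Translating its point $(e,e^{p+1})$ to the origin gives the curve
\[
y=x^{p+1}+ex^p+e^px.
\]
The translate determines $e$. So $Z$ has trivial stabilizer, and its translates form a very ample family. In particular, if the germ of $Z$ at a point is defined over some field after translation to the origin, then the point itself is defined over that field.
\end{example}

Galois conjugation over $\Lambda$ moves the point $(\Psi(f),\Psi(f^{p+1}))$ by translations. So the germ of its locus, translated to the origin, is defined over $\Lambda$. We will show that in a suitable formal coordinate on $\Ga$ this germ is one of the curves of Example \ref{E: curve}. Its parameter $e\in\Lambda$ will be the image of $f$.

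\subsection{Formal Coordinates}

We first choose the coordinate on $\Ga$.

\begin{lemma}\label{L: conjugate}
Let $\theta:k\to K((F))$ be a ring homomorphism, and let $\varphi\in K((F))^\times$ satisfy $\varphi\theta(c)=\theta(c^p)\varphi$ for all $c\in k$. There are $u\in K((F))^\times$ and an embedding $\sigma:k\to K$ such that $u\theta(c)u^{-1}=\sigma(c)$ for all $c$, and $u\varphi u^{-1}=F$.
\end{lemma}
\begin{proof}
As $k^\times$ is divisible, $\theta(k^\times)\subset K[[F]]^\times$. Let $\sigma(c)$ be the constant term of $\theta(c)$. Suppose that $\theta(c)\equiv\sigma(c)+\delta(c)F^n$ modulo $F^{n+1}$ for all $c$, where $n\geq1$. Since $\theta(c)$ and $\theta(c')$ commute,
\[
\delta(c)\bigl(\sigma(c')^{p^n}-\sigma(c')\bigr)=\delta(c')\bigl(\sigma(c)^{p^n}-\sigma(c)\bigr).
\]
Taking $c'\notin\Ff_{p^n}$ gives $\delta(c)=b(\sigma(c)^{p^n}-\sigma(c))$ for a fixed $b\in K$. Conjugation by $1-bF^n$ then removes the term $\delta(c)F^n$. The product of these conjugations converges, so we may assume $\theta=\sigma$.

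Now write $\varphi=\sum b_iF^i$. The hypothesis says $b_i\sigma(c)^{p^i}=b_i\sigma(c)^p$ for all $c$, so $\varphi=b_1F$. Conjugate once more, by some $\lambda\in K$ with $\lambda^{p-1}=b_1$.
\end{proof}

Next we set up Taylor expansion at the generic point of $Y$. Let $t_1,\dots,t_n$ be a separating transcendence basis of $L/K$. Let $\CP=\Lambda[[\tau_1,\dots,\tau_n]]^{\pf}$, with maximal ideal $\mathfrak n$. Its elements are power series with exponents in $\Zz[1/p]$ of bounded denominator. By Hensel's lemma there is a unique $K$-algebra homomorphism $T:\Lambda\to\CP$ such that $T(t_i)=t_i+\tau_i$ and $T(x)$ has constant term $x$. Put
\[
\Delta x=T(x)-x\in\mathfrak n.
\]
The ideal $\mathfrak n$ is a left $K((F))$-vector space, with $\sum b_iF^i$ sending $z$ to $\sum b_iz^{p^i}$. The $\Ee$-linear map $\Delta:\Lambda/K\to\mathfrak n$ therefore extends to a $\Dd$-linear map $\Delta:\CM\to\mathfrak n$.

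Call $z_1,\dots,z_n\in\mathfrak n$ a \emph{coordinate system} if substituting them for the variables gives an isomorphism $\Lambda[[Z_1,\dots,Z_n]]^{\pf}\to\CP$.

\begin{lemma}\label{L: taylor}
\leavevmode
\begin{enumerate}
\item Let $x_1,\dots,x_n$ be a transcendence basis of $\Lambda/K$, and let $w_i\in K((F))^\times$. Then $w_1\Delta x_1,\dots,w_n\Delta x_n$ is a coordinate system.
\item Let $t$ be a separating element of a pencil $N$. For $x\in N$, the series $T(x)$ lies in $\Lambda[[\Delta t]]$, and its derivative with respect to $\Delta t$ is $T(dx/dt)$.
\item For $t$ as in (2) and $w\in K((F))^\times$, the ring $\Lambda[[w\Delta t]]^{\pf}$ depends only on $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The field $\Lambda$ is the perfection of a finite separable extension of $K(x_1,\dots,x_n)$. So there is a second Taylor map $T':\Lambda\to\Lambda[[Z_1,\dots,Z_n]]^{\pf}$, with $T'(x_i)=x_i+Z_i$. By the uniqueness in Hensel's lemma, the substitution $Z_i\mapsto\Delta x_i$ carries $T'$ to $T$, and the substitution $\tau_i\mapsto T'(t_i)-t_i$ carries $T$ to $T'$. Both composites fix the variables, so the substitutions are mutually inverse. Finally, each $w_i$ is a power of $F$ times a unit of $K[[F]]$. So $Z_i\mapsto w_iZ_i$ is an automorphism of $\Lambda[[Z_1,\dots,Z_n]]^{\pf}$.

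(2) By the same uniqueness, $T|_N$ is the Taylor map $N\to N[[Z]]$ with $t\mapsto t+Z$, followed by $Z\mapsto\Delta t$. The two sides of the formula for the derivative are derivations that agree on $K(t)$, hence on $N$.

(3) If $t'$ is another separating element, then $dt'/dt\neq0$. So $\Delta t'$ is a uniformizer of $\Lambda[[\Delta t]]$ by (2). The factor $w$ is handled as in (1).
\end{proof}

\subsection{From Correspondences to Functions}

We come to the main algebraic result of the paper.

\begin{theorem}\label{T: ring}
Suppose $\alpha:H(R)\to H(L)$ preserves pencils and is non-degenerate. Then there is a ring homomorphism $\Phi:\CR\to\CO(Y)^{\pf}$ such that for every $f\in\CR\setminus k$:
\begin{enumerate}
\item $\Phi(f)\in N_f^{\pf}\setminus K$.
\item The group $\alpha[kf]\cap[K\Phi(f)]$ is infinite.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $s,\Psi,\theta,\varphi$ from Proposition \ref{P: linear}. Computing $\Psi((cf)^p)$ in two ways gives $\varphi\theta(c)=\theta(c^p)\varphi$. Take $u$ and $\sigma$ from Lemma \ref{L: conjugate}, identify $k$ with $\sigma(k)\sub K$, and put
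\[
\psi(f)=u\,\Delta\Psi(f)\in\mathfrak n.
\]
Then $\psi$ is $k$-linear, vanishes on $k$, and satisfies $\psi(f^p)=\psi(f)^p$.

Every nonzero element of $\CM_N$ is a $\Dd$-multiple of a separating element of $N$. So for $f\notin k$ we can write
\begin{equation}\label{E: form}
\psi(f)=w\Delta t,\qquad w\in K((F))^\times,\quad t\in N_f\setminus N_f^p.
\end{equation}
By Lemma \ref{L: taylor}(1), $\psi(f)\neq0$, and $\psi(f),\psi(g)$ are part of a coordinate system whenever $N_f\neq N_g$. By Lemma \ref{L: taylor}(3) there is a unique expansion
\[
\psi(f^{p+1})=\sum_mq_m(f)\,\psi(f)^m,\qquad q_m(f)\in\Lambda,
\]
where $m$ ranges over the positive elements of $\Zz[1/p]$. Guided by Example \ref{E: curve}, we define $\Phi(f)=q_p(f)$ for $f\notin k$, and $\Phi(c)=c$ for $c\in k$.

\begin{claim}
The coefficient $q=q_{p+1}(f)$ does not depend on $f$. If $N_f\neq N_g$, then
\begin{equation}\label{E: product}
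\psi(fg)=q\,\psi(f)\psi(g)+\Phi(g)\psi(f)+\Phi(f)\psi(g).
\end{equation}
\end{claim}
\begin{proof}
Suppose $N_f\neq N_g$. Put $x=\psi(f)$ and $y=\psi(g)$, and for $c\in k$ put $Q_m(c)=q_m(f+cg)$. Expanding $(f+cg)^{p+1}$ gives
\[
\psi(f^{p+1})+c\,\psi(f^pg)+c^p\psi(fg^p)+c^{p+1}\psi(g^{p+1})=\sum_mQ_m(c)(x+cy)^m.
\]
As a function of $c$, the coefficient of each monomial in $x,y$ on the left is a $\Lambda$-linear combination of the $c^j$ with $j\in J=\{0,1,p,p+1\}$. On the right, $x^m$ and $y^m$ have coefficients $Q_m(c)$ and $c^mQ_m(c)$. Since $k$ is infinite, $Q_m$ is a combination of those $c^j$ with $j\in J$ and $j+m\in J$.

So $Q_m=0$ unless $m\in\{1,p-1,p,p+1\}$. If $p>2$, then $Q_{p-1}=\beta c$ for some $\beta$, and $x^{p-2}y$ has coefficient $-\beta c^2$. This forces $\beta=0$. In every characteristic, then, only $Q_1$, $Q_p$ and $Q_{p+1}$ survive. They are polynomials of degree at most $p$, $1$ and $0$, respectively.

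Now compare powers of $c$. The coefficient of $c^{p+1}$ shows that $q_{p+1}(g)=Q_{p+1}=q_{p+1}(f)$, and that the coefficient of $c$ in $Q_p$ is $\Phi(g)$. By non-degeneracy, $q$ is the same for all nonconstant functions. The coefficient of $c$ shows that
\[
\psi(f^pg)\in qx^py+\Phi(g)x^p+\Lambda y+\Lambda x.
\]
Apply this to $f^{1/p}$ in place of $f$. We get
\[
\psi(fg)=qxy+\Phi(g)x+\beta_1y+\beta_2x^{1/p}
\]
for some $\beta_1,\beta_2\in\Lambda$. Exchanging $f$ and $g$ shows that $\beta_1=\Phi(f)$ and $\beta_2=0$.
\end{proof}

\begin{claim}
The map $\Phi:\CR\to\Lambda$ is a ring homomorphism, \eqref{E: product} holds for all $f,g\in\CR$, and $q\in\Ff_p^\times$.
\end{claim}
\begin{proof}
For each $f$, including constant $f$, equation \eqref{E: product} holds for all $g$ outside a proper $k$-subspace of $\CR$. For $f\notin k$ this subspace is $\Psi^{-1}(\CM_{N_f})$. A vector space over $k$ is not a finite union of proper subspaces. So one nonconstant $g$ serves for any finite set of $f$'s. Solving \eqref{E: product} for $\Phi(f)$ shows that $\Phi$ is $k$-linear. Both sides of \eqref{E: product} are now linear in $g$, so the equation holds for all $f$ and $g$.

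Computing $\psi(fgh)$ as $\psi(f\cdot gh)$ and as $\psi(fg\cdot h)$ gives
\[
\bigl(\Phi(gh)-\Phi(g)\Phi(h)\bigr)\psi(f)=\bigl(\Phi(fg)-\Phi(f)\Phi(g)\bigr)\psi(h).
\]
Given $h\notin k$, choose $f$ with $N_f\neq N_h$. Then $\psi(f)$ and $\psi(h)$ are linearly independent over $\Lambda$, so $\Phi(gh)=\Phi(g)\Phi(h)$. For $h\in k$ this holds by linearity.

By \eqref{E: product}, the map $\Phi+q\psi:\CR\to\CP$ is also a ring homomorphism. Evaluating it at $f^p$ gives $q\psi(f)^p=q^p\psi(f)^p$, so $q\in\Ff_p$. If $q=0$, then $\psi$ is a derivation along $\Phi$ and kills all $p$-th powers. This is impossible, as $\CR$ is perfect and $\psi\neq0$.
\end{proof}

Replacing $u$ by $qu$, we may assume that \eqref{E: product} holds with $q=1$. Then
\begin{equation}\label{E: germ}
\psi(f^{p+1})=\psi(f)^{p+1}+\Phi(f)\psi(f)^p+\Phi(f)^p\psi(f).
\end{equation}
This is the translate in Example \ref{E: curve} with $e=\Phi(f)$. We identify its parameter by computing its slope.

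\begin{claim}
For $f\notin k$ we have $\Phi(f)\in N_f^{\pf}\setminus K$.
\end{claim}
\begin{proof}
Replacing $f$ by $f^{p^j}$ for a suitable $j\in\Zz$, we may assume that $w$ in \eqref{E: form} is a unit of $K[[F]]$. Let $w_0\in K^\times$ be its constant term. By \eqref{E: germ}, $\psi(f^{p+1})$ lies in $\Lambda[[\Delta t]]$, and its derivative with respect to $\Delta t$ is $w_0(\psi(f)+\Phi(f))^p\neq0$.

By \eqref{E: form} we can also write $\psi(f^{p+1})=F^iw'\Delta t'$, where $t'$ is a separating element of $N_f$ and $w'$ is a unit of $K[[F]]$ with constant term $w_0'$. The series $w'\Delta t'$ is a uniformizer of $\Lambda[[\Delta t]]$. So $i\geq0$, and in fact $i=0$ because the derivative is nonzero. Lemma \ref{L: taylor}(2) now gives
\[
w_0'\,T(dt'/dt)=w_0\bigl(\psi(f)+\Phi(f)\bigr)^p.
\]
Thus $\Phi(f)+\psi(f)=T(e)$, where $e=(w_0'w_0^{-1}\,dt'/dt)^{1/p}\in N_f^{\pf}$. Comparing constant terms gives $\Phi(f)=e$. Finally $\Delta e=\psi(f)\neq0$, so $e\notin K$.
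\end{proof}

This proves (1). Now fix $f\notin k$ and choose $g$ with $N_g\neq N_f$. The images of $(f,g,-f-g)$ under $\Phi$ and under $\Psi$ are nonzero triples as in Lemma \ref{L: three terms}, so they are proportional. By Proposition \ref{P: linear}(2), the map $\mu\mapsto\alpha[\mu f]$ represents $s'\otimes\Phi(f)$ for some nonzero $s'\in\CQ$. Hence $\alpha[\mu f]=[s'(\mu)\Phi(f)]$ for all $\mu$ in a subgroup of finite index in $k$. This proves (2).

In particular, $[\lambda\Phi(f)]$ is unramified on $Y$ for infinitely many $\lambda$. By Lemma \ref{L: ramification}(2), $\Phi(f)$ has no pole along a prime divisor of $Y$. As $Y$ is normal, $\Phi(f)\in\CO(Y)^{\pf}$.
\end{proof}

\subsection{Uniqueness}

Property (1) of Theorem \ref{T: ring} determines $\Phi$ up to Frobenius:

\begin{lemma}\label{L: unique}
Let $\Phi,\Phi':\CR\to\Lambda$ be ring homomorphisms. Suppose that for each $f\notin k$ the elements $\Phi(f)$ and $\Phi'(f)$ lie outside $K$ and have the same pencil, and that these pencils are not all equal. Then $\Phi'=\Fr^j\circ\Phi$ for some $j\in\Zz$.
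\end{lemma}
\begin{proof}
Suppose $\Phi(f)$ and $\Phi(g)$ have different pencils. Apply Lemma \ref{L: three terms} to the images of $(f,g,-f-g)$. It gives $\delta\in\Dd^\times$ with $\Phi'(f)=\delta\Phi(f)$ and $\Phi'(g)=\delta\Phi(g)$ in $\CM$. Either equation determines $\delta$, so one $\delta$ serves for all functions.

Replacing $f$ by $cf$ gives $\delta\Phi(c)=\Phi'(c)\delta$ for $c\in k$. Write $\delta=\sum b_jF^j$. Whenever $b_j\neq0$, we get $\Phi'(c)=\Phi(c)^{p^j}$ for all $c$. So $\delta=bF^j$ is a monomial.

Replace $\Phi$ by $\Fr^j\circ\Phi$. Then $\Phi'(f)=b\Phi(f)+\varepsilon(f)$ with $\varepsilon(f)\in K$. If $x=\Phi(f)$ and $y=\Phi(g)$ have different pencils, they are algebraically independent, and
\[
(bx+\varepsilon(f))(by+\varepsilon(g))=bxy+\varepsilon(fg).
\]
So $b=1$ and $\varepsilon(f)=0$. This applies to every $f\notin k$, and the lemma follows.
\end{proof}

\section{Applications to Fundamental Groups}

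\subsection{Open Homomorphisms}

We apply Theorem \ref{T: ring} to all finite \'etale covers at once. Uniqueness then makes the result equivariant.

\begin{theorem}\label{T: hom}
Let $\rho:\pi_1(Y)\to\pi_1(X)$ be an open homomorphism that does not factor through a curve. Then there is a ring homomorphism $\Phi:\CO(\tilde X)^{\pf}\to\CO(\tilde Y)^{\pf}$ satisfying \eqref{E: equivariant}. It is injective, and unique up to a power of Frobenius. Moreover $\dim X\geq2$.
\end{theorem}
\begin{proof}
For an open normal subgroup $\Pi$ of $\pi_1(X)$, let $R_\Pi$ be the ring of the corresponding cover of $X$. Let $Y_\Pi$ be the cover of $Y$ corresponding to $\rho^{-1}(\Pi)$, and $L_\Pi$ its function field. By Corollary \ref{C: preserves}, the map $\alpha_\Pi:H(R_\Pi)\to H(L_\Pi)$ induced by $\rho$ preserves pencils. These maps are compatible with shrinking $\Pi$, and
\begin{equation}\label{E: alpha}
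\alpha_\Pi(\rho(\gamma)a)=\gamma\,\alpha_\Pi(a)\qquad\text{for }\gamma\in\pi_1(Y).
\end{equation}
By Remark \ref{R: pencils}, the field $\bar N_f$ attached to a nonconstant $f\in\CO(\tilde X)^{\pf}$ does not depend on the level $\Pi$ at which it is computed. Also $N_{\rho(\gamma)f}=\gamma N_f$ at each level.

\begin{claim}
Some $\alpha_\Pi$ is non-degenerate.
\end{claim}
\begin{proof}
Otherwise every $\bar N_f$ equals $\bar N$, where $N$ is the pencil of $L$ attached to a nonconstant element of $R$. Let $\gamma\in\pi_1(Y)$ come from the kernel of $\Gal(L^{\mathrm{sep}}/L)\to\Gal(N^{\mathrm{sep}}/N)$. Then $\gamma$ fixes $\bar N\cap L_\Pi$ pointwise, so it fixes $\im\alpha_\Pi$.

By \eqref{E: alpha}, for $f\in R_\Pi$ all the classes $[\mu(\rho(\gamma)f-f)]$ with $\mu\in k$ lie in the finite group $\ker\alpha_\Pi$. By Lemma \ref{L: ramification}, $\rho(\gamma)f=f+c$ for some $c\in k$. The same holds for $f^{p+1}$, so $cf^p+c^pf$ is constant. For $f\notin k$ this forces $c=0$. As $\Pi$ was arbitrary, $\rho(\gamma)=1$. Thus $\rho$ factors through a curve, contrary to assumption.
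\end{proof}

Fix $\Pi_0$ with $\alpha_{\Pi_0}$ non-degenerate. Then $\alpha_\Pi$ is non-degenerate for all $\Pi\sub\Pi_0$, and Theorem \ref{T: ring} gives $\Phi_\Pi:R_\Pi^{\pf}\to\CO(Y_\Pi)^{\pf}$. By Lemma \ref{L: unique}, after composing with powers of Frobenius we may assume that each $\Phi_\Pi$ extends $\Phi_{\Pi_0}$. A power of Frobenius is determined by its effect on any infinite set. So the same lemma shows that the $\Phi_\Pi$ are compatible. Let $\Phi$ be their union.

The map $\Phi$ is injective, since it embeds $k$ and sends nonconstant functions to nonconstant functions. Its image contains two functions that are algebraically independent over $K$, so $\dim X\geq2$. For $\gamma\in\pi_1(Y)$, the homomorphism $\gamma^{-1}\circ\Phi\circ\rho(\gamma)$ also sends each nonconstant $f$ into $\bar N_f\setminus K$, and it agrees with $\Phi$ on $k$. By Lemma \ref{L: unique} it equals $\Phi$. This is \eqref{E: equivariant}.

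Finally, suppose $\Phi'$ also satisfies \eqref{E: equivariant}. Then $\Phi'$ maps $R_\Pi$ into $L_\Pi^{\pf}$. Applying \eqref{E: equivariant} to a root of $z^p-z=f$ gives $\alpha_\Pi[f]=[\Phi'(f)]$ for $f\in R_\Pi$. So for $f\notin k$, the infinite group $\alpha_\Pi[kf]$ is contained in $[K\Phi'(f)]$. Hence $\Phi'(f)\notin K$, and its pencil is $N_f$ by Remark \ref{R: pencils}. By Lemma \ref{L: unique}, $\Phi'$ and $\Phi$ differ by a power of Frobenius.
\end{proof}

By \eqref{E: equivariant}, $\Phi$ restricts to an injection $\CR\to\CO(Y)^{\pf}$. This proves Theorem \ref{T: intro hom}. Over $\overline{\Ff}_p$ the result takes the following form.

\begin{corollary}
Suppose $k=K=\overline{\Ff}_p$ and $\dim X\geq2$. Then $\pi_1$ gives a bijection between:
\begin{enumerate}
\item dominant morphisms of schemes $Y^{\pf}\to X^{\pf}$, modulo powers of Frobenius;
\item open homomorphisms $\pi_1(Y)\to\pi_1(X)$ that do not factor through a curve, modulo conjugation.
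\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{T: hom}, we need only check that a dominant morphism, given by $\Phi:\CR\to\CO(Y)^{\pf}$, induces a homomorphism as in (2). Composing with a power of Frobenius, we may assume $\Phi(R)\sub\CO(Y)$. Since $\Phi$ maps $k$ onto $K$, it then defines a dominant morphism of varieties over one field. So the induced homomorphism is open. If it factored through the pencil $N$, then $[K\Phi(f)]\sub H(N)$ for all $f\in R$. By Lemmas \ref{L: two pencils} and \ref{L: ramification} we would get $\Phi(R)\sub N$, contradicting $\dim X\geq2$.
\end{proof}

\subsection{Isomorphisms}

In this subsection $Y$ is affine and $\dim Y\geq2$. The ring $\CO(Y)$ then contains functions with different pencils. By Lemmas \ref{L: two pencils} and \ref{L: ramification},
\begin{equation}\label{E: not a curve}
H(\CO(Y))\not\sub H(N)\qquad\text{for every pencil }N.
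\end{equation}

\begin{theorem}\label{T: isom}
Every isomorphism $\rho:\pi_1(Y)\to\pi_1(X)$ is induced by an isomorphism of schemes $Y^{\pf}\to X^{\pf}$, unique up to a power of Frobenius.
\end{theorem}
\begin{proof}
By \eqref{E: not a curve}, $\rho$ does not factor through a curve. Theorem \ref{T: hom} gives a homomorphism $\Phi$ inducing $\rho$, and shows that $\dim X\geq2$. So it also gives a homomorphism $\Phi'$ inducing $\rho^{-1}$. The composites $\Phi'\circ\Phi$ and $\Phi\circ\Phi'$ induce identity maps. By uniqueness they are powers of Frobenius, so $\Phi$ is bijective. Taking invariants gives the isomorphism $\CR\to\CO(Y)^{\pf}$.
\end{proof}

\begin{theorem}\label{T: solvable}
If $\pi_1(X)^{[3]}\cong\pi_1(Y)^{[3]}$, then $X^{\pf}\cong Y^{\pf}$.
\end{theorem}
\begin{proof}
The isomorphism induces a bijection $\alpha:H(R)\to H(\CO(Y))$. By Corollary \ref{C: preserves}, both $\alpha$ and $\alpha^{-1}$ preserve pencils. By \eqref{E: not a curve}, $\alpha$ is non-degenerate. Theorem \ref{T: ring} gives $\Phi:\CR\to\CO(Y)^{\pf}$, whose image contains two independent functions. So $\dim X\geq2$, and by symmetry $\alpha^{-1}$ gives $\Phi':\CO(Y)^{\pf}\to\CR$.

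Let $f\in\CR\setminus k$, and let $M$ be the pencil of $\Phi'(\Phi(f))$ in $k(X)$. By Theorem \ref{T: ring}(1), applied to $\alpha^{-1}$, we have $\alpha^{-1}[K\Phi(f)]\sub H(M)$. By Theorem \ref{T: ring}(2), applied to $\alpha$, it follows that $[kf]\cap H(M)$ is infinite. So $M$ is the pencil of $f$, by Lemma \ref{L: two pencils}. Now Lemma \ref{L: unique}, applied to $\Phi'\circ\Phi$ and the identity, shows that $\Phi'\circ\Phi$ is a power of Frobenius. The same holds for $\Phi\circ\Phi'$, so $\Phi$ is an isomorphism.
\end{proof}

We end with the case left open by Theorem \ref{T: intro hom}. When only one pencil occurs there are no relations among three pencils, and the argument of Proposition \ref{P: linear} cannot begin.

\begin{question}\label{Q: curves}
Let $C$ be a smooth affine curve. Which open homomorphisms $\pi_1(C)\to\pi_1(X)$ are induced by morphisms of perfections? In particular, over $\overline{\Ff}_p$, can there be an open homomorphism $\pi_1(C)\to\pi_1(X)$ with $\dim X\geq2$?
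\end{question}

\end{document}
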